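\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Non-oscillating trajectories in dimension three are o-minimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

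\begin{document}

\begin{abstract}
Let $\Gamma$ be a non-oscillating trajectory at a singular point of a real analytic vector field on $\RR^n$. We prove that the expansion of $\RR_{\an}$ by $\Gamma$ is o-minimal if $n=3$, and we give a counterexample for $n=4$. This answers a question of Rolin, Sanz and Sch\"afke. For $n=3$, all such trajectories that are not interlaced with another one are definable in a single o-minimal structure, which we construct from Hausdorff limits of leaves.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\xi$ be a real analytic vector field near $0\in\RR^n$ with $\xi(0)=0$. A \textbf{trajectory at $0$} of $\xi$ is the image $\Gamma$ of a nonconstant solution $\gamma:[0,\infty)\to\RR^n$ of $\xi$ or $-\xi$ that tends to $0$. It is \textbf{non-oscillating} if, for every semianalytic set $A$, the point $\gamma(t)$ eventually stays in $A$ or eventually stays outside $A$. This condition is necessary for the expansion $\RR_{\an,\Gamma}$ of $\RR_{\an}$ by $\Gamma$ to be o-minimal, and for $n=2$ it is sufficient \cite{LR,Spe}. Rolin, Sanz and Sch\"afke \cite{RSS} proved o-minimality for systems $x^{p+1}y'=A(x,y)$ under hypotheses on the eigenvalues and the Stokes coefficients. They found a counterexample for $n=5$ and asked what happens for $n=3$ and $n=4$ \cite[Section 2.4, Question 2]{RSS}. The question for general vector fields is posed in \cite[Introduction]{LSS2}.

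To describe what is known for $n=3$, recall that a \textbf{pencil} consists of all trajectories at $0$ having a given sequence of iterated tangents under point blowings-up. Two non-oscillating trajectories are \textbf{interlaced} if, in some analytic coordinates, they are the graphs of maps $f,\tilde f:(0,\epsilon]\to\RR^2$ such that the argument of $\tilde f(x)-f(x)$ tends to $\pm\infty$ as $x\to0$. Cano, Moussu and Sanz \cite{CMS2} showed that a pencil of non-oscillating trajectories is either interlaced or subanalytically separated. Le Gal, Sanz and Speissegger proved o-minimality for each trajectory of an interlaced pencil \cite{LSS2}, and for separated pencils of linear systems \cite{LSS1}. They left the general separated case open, both for one trajectory and for the whole pencil. Our main result settles both problems.

\begin{thmA}
Let $\Gamma$ be a non-oscillating trajectory at $0$ of an analytic vector field $\xi$ near $0\in\RR^3$.
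\begin{enumerate}
\item The structure $\RR_{\an,\Gamma}$ is o-minimal.
\item There is an o-minimal expansion $\T$ of $\RR_{\an}$, independent of $\xi$ and $\Gamma$, in which $\Gamma$ is definable unless it is interlaced with a non-oscillating trajectory of its pencil. In particular, the expansion of $\RR_{\an}$ by all trajectories of a separated pencil is o-minimal.
\end{enumerate}
\end{thmA}

The exception in (2) is unavoidable, since no o-minimal structure defines two interlaced trajectories. In the remaining dimension the answer is negative:

\begin{thmB}
There is a polynomial system $x^3y'=A(x,y)$, with $y\in\RR^3$, that has a solution whose graph $\Gamma\subseteq\RR^4$ is a non-oscillating trajectory at $0$ and for which $\RR_{\an,\Gamma}$ is not o-minimal.
\end{thmB}

Thus non-oscillation implies o-minimality exactly when $n\le3$. The trajectory of Theorem B oscillates with respect to a \emph{subanalytic} set; we do not know whether $\RR^4$ contains a counterexample without this feature.

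The proofs in \cite{RSS,LSS2} rest on quasi-analyticity, which can fail in a separated pencil. We use instead the idea of Lion and Speissegger \cite{LiS}, which goes back to Lion and Rolin \cite{LR}: Hausdorff limits of leaves are tame as soon as the leaves obey uniform bounds on the number of components, even if they do not form a definable family. For Rolle leaves these bounds come from Khovanskii's theory \cite{Kh}. Our trajectories have codimension two, and we cut them out by invariant surfaces whose tangent planes are only \emph{close} to definable plane fields. The relevant definitions are in Section \ref{def}. In Section \ref{towards} we extend Khovanskii's bound to this situation (see \cite{CY} for related estimates on rotation) and study the limits. Section \ref{omin} deduces o-minimality, following Wilkie \cite{Wil} and Speissegger \cite{Spe}. Theorem A is proved in Section \ref{proofA}, where we also use resolution of singularities and, for the interlaced case, the theorem of \cite{LSS2}. Theorem B is proved in Section \ref{proofB}.

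\section{The definitions}\label{def}

In Sections \ref{def}--\ref{omin}, ``definable'' refers to a fixed o-minimal expansion $\R$ of the real field, with parameters. We use cell decomposition, triangulation and triviality from \cite{vdD}. The norm $|\cdot|$ is the maximum norm. For a locally closed $M\subseteq\RR^m$ and $\epsilon>0$, put
$$M^\epsilon:=\{x\in M:\ |x|\le1/\epsilon,\ \dist(x,\cl(M)\setminus M)\ge\epsilon\}.$$
These sets are compact, and their interiors in $M$ exhaust $M$.

A \textbf{system} of $n$ forms is a pair $(M,\omega)$, where $M\subseteq\RR^m$ is a definable $C^1$-submanifold and $\omega=(\omega_1,\dots,\omega_n)$ is a tuple of definable, continuous $1$-forms on $M$. We call $\omega$ a \textbf{coframe} if each $\omega_x:T_xM\to\RR^n$ is bijective.

\begin{df}
Let $\delta\ge0$. A $C^1$-map $u:M\to\RR^n$, not necessarily definable, is \textbf{$\delta$-adapted} to $\omega$ if, whenever $u_i(x)=0$, there is an $a>0$ such that
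\begin{equation}\label{adapted}
|a\,du_i(v)-\omega_i(v)|\le\delta\,|\omega(v)|\qquad\text{for all }v\in T_xM.
\end{equation}
The set $W=u^{-1}(0)$ is then a \textbf{$\delta$-leaf} of $(M,\omega)$ if, in addition, it contains every $C^1$-path in $M$ that is tangent to $\ker\omega$ and meets $W$.
\end{df}

\begin{rmks}
\begin{enumerate}
\item Let $\delta<1$. At a zero of a $\delta$-adapted map $u$ we have $\ker du=\ker\omega$. If $\omega$ is a coframe, then $du$ is bijective there and defines the same orientation as $\omega$.
\item The trace of a $\delta$-leaf on a definable $C^1$-submanifold of $M$ is a $\delta$-leaf of the restricted system. A product of $\delta$-leaves is a $\delta$-leaf of the product system. We may increase $n$ by appending zeros to $\omega$ and $u$.
\end{enumerate}
\end{rmks}

\begin{df}
A collection $\LL$ of subsets of a fixed bounded set in $\RR^m$ is \textbf{quasi-pfaffian} if there is an $n\ge1$ with the following property. For every $\delta>0$ there are $N\in\mathbb N$ and a definable family $(M_\lambda,\omega_\lambda)$ of systems of $n$ forms such that each $L\in\LL$ is covered by at most $N$ manifolds $M_\lambda$ for which $L\cap M_\lambda$ is a $\delta$-leaf of $(M_\lambda,\omega_\lambda)$.
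\end{df}

We give the compact subsets of $\RR^m$ the Hausdorff topology, with $\emptyset$ an isolated point, and we write $\Pi$ for the projection on the first $m$ coordinates. A \textbf{limit family} in $\RR^m$ is a subset of the closure of $\{\cl\Pi(L):L\in\LL\}$, for some quasi-pfaffian $\LL$ in some $\RR^{m+r}$. A \textbf{limit} is a member of a limit family. Every sequence in a limit family has a convergent subsequence.

\begin{rmks}
\begin{enumerate}\setcounter{enumi}{2}
\item Uniformly bounded definable families are quasi-pfaffian: decompose into cells and take $\omega=0$ and $u=0$.
\item Let $\LL$ and $\LL'$ be quasi-pfaffian. By Remark (2) and cell decomposition, so are the collections of all $L\times L'$, of all $(L\times\{0\})\cup(L'\times\{1\})$ (when the ambient spaces agree), and of all $L\cap Y$ with $Y$ in a given definable family. Coordinates may also be permuted.
\end{enumerate}
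\end{rmks}

\section{Towards the proof of Theorem A}\label{towards}

\subsection*{Counting zeros}
Let $E_i$ be the free abelian group on the $i$-element subsets of $\{1,\dots,n\}$, with the simplicial boundary $\partial:E_i\to E_{i-1}$. In particular $E_0=\ZZ\cdot\emptyset$. For $J\subseteq\{1,\dots,n\}$ and $p\in\RR^n$, let $p_{J^c}$ be the tuple of coordinates of $p$ with index outside $J$. We say that $J$ is \textbf{$\eta$-transverse} to a subspace $P\subseteq\RR^n$ if $|p_{J^c}|\ge\eta|p|$ for all $p\in P$, and \textbf{transverse} if this holds for some $\eta>0$. A chain in $E_i$ is ($\eta$-)transverse to $P$ if all sets occurring in it are.

\begin{lemma}\label{matroid}
Let $0\le j<n$ and $0<\eta\le1$. There are $\eta'\in(0,\eta]$ and a finite semialgebraic partition of the Grassmannian of $j$-planes in $\RR^n$ with the following property. For each class $\alpha$ of the partition, there are a group $Z_\alpha$ of cycles in $E_{n-j-1}$ and a homomorphism $h_\alpha:Z_\alpha\to E_{n-j}$ with $\partial h_\alpha=\mathrm{id}$ such that, for all $P\in\alpha$,
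\begin{enumerate}
\item[(i)] $Z_\alpha$ contains every cycle in $E_{n-j-1}$ that is $\eta$-transverse to $P$;
\item[(ii)] every chain in the image of $h_\alpha$ is $\eta'$-transverse to $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a $j$-plane $P_0$. The sets transverse to $P_0$ are the independent sets of the matroid of rank $n-j$ formed by the images of the standard basis vectors in $\RR^n/P_0$. The complex of independent sets of a matroid is shellable, so its reduced homology vanishes below the top dimension \cite{Bj}. Hence every element of the group $Z$ of cycles in $E_{n-j-1}$ transverse to $P_0$ bounds a chain transverse to $P_0$. As $Z$ is free, we can choose this chain by a homomorphism $h$.

For $P$ near $P_0$, every set $\eta$-transverse to $P$ is transverse to $P_0$, and every set transverse to $P_0$ is $\eta'$-transverse to $P$, for some $\eta'>0$ depending only on $P_0$. So $Z$ and $h$ work on a ball around $P_0$. Finitely many such balls cover the Grassmannian.
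\end{proof}

\begin{thm}\label{count}
For each $n$ there is a $\delta_n\in(0,1)$ with the following property. For every definable family of systems $(M_\lambda,\omega_\lambda)$ of $n$ forms in which each $\omega_\lambda$ is a coframe, there is an $N$ such that every map that is $\delta_n$-adapted to some $\omega_\lambda$ has at most $N$ zeros.
\end{thm}

\begin{proof}
We use induction on $n$. For $n=0$ the sets $M_\lambda$ are uniformly finite, and we take $\delta_0:=1/2$. Let $n>0$. Put $\eta_n:=1$ and, for $j=n-1,\dots,0$, let $\eta_j$ be the number $\eta'$ that Lemma \ref{matroid} gives for $j$ and $\eta_{j+1}$. Fix the corresponding classes and homomorphisms, and put
$$\eta:=\eta_0,\qquad \delta=\delta_n:=\tfrac12\,\eta\,\min_{j<n}\delta_j.$$
Let $(M,\omega)$ be in the family, oriented by $\omega$, and let $u$ be $\delta$-adapted with at least $p$ zeros. Choose $\epsilon$ such that $p$ of them lie in the interior $S_n$ of $A:=M^\epsilon$ in $M$. Below, ``bounded'' means bounded in terms of the family alone.

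\smallskip\noindent\emph{Step 1: a filtration.}
Put $A_n:=A$ and $A_{n-1}:=A\setminus S_n$. Suppose that $j<n$ and that a compact definable set $A_j$ of dimension at most $j$ has been defined. Let $S_j$ be the set of points of $A_j$ having a neighbourhood in which
\begin{enumerate}
\item[(a)] $A_j$ is a $C^1$-manifold of dimension $j$;
\item[(b)] for $y\in A_j$, every limit of spaces $T_{y_k}S_{j+1}$ with $y_k\to y$ contains $T_yA_j$;
\item[(c)] the class of the $j$-plane $\omega(T_yA_j)$ does not depend on $y\in A_j$.
\end{enumerate}
Put $A_{j-1}:=A_j\setminus S_j$. This set is compact, and it has dimension less than $j$ by cell decomposition and the existence of definable Whitney stratifications \cite{Loi}. The sets $A_j$ and $S_j$ form definable families with parameters $\lambda$ and $\epsilon$. So there is a definable triangulation of $A$, compatible with all $A_j$, with a bounded number of simplices. We identify $A$ with this complex and regard simplices as open. Each $j$-simplex of $A_j$ is an open subset of $S_j$. We orient the $n$-simplices by $\omega$ and the others arbitrarily.

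\smallskip\noindent\emph{Step 2: chains.}
For $j=n,\dots,0$ we construct $G_j=\sum_\sigma\sigma\otimes g_\sigma$, where $\sigma$ ranges over the $j$-simplices of $A_j$ and $g_\sigma\in E_{n-j}$, such that
\begin{enumerate}
\item[(i)] $g_\sigma$ is $\eta_j$-transverse to $\omega(T_xS_j)$ for all $x\in\sigma$;
\item[(ii)] $(\partial\otimes1)G_j$ is supported on $A_{j-1}$, and $(\partial\otimes\partial)G_j=0$;
\item[(iii)] $(1\otimes\partial)G_{j}=(\partial\otimes1)G_{j+1}$ if $j<n$.
\end{enumerate}
Take $G_n:=\sum_\sigma\sigma\otimes\emptyset$. Here (ii) holds because the $n$-simplices are coherently oriented in the manifold $S_n$.

Given $G_j$ with $j\ge1$, write $(\partial\otimes1)G_j=\sum_\tau\tau\otimes q_\tau$, where $\tau$ ranges over the $(j-1)$-simplices of $A_{j-1}$. Each $q_\tau$ is a cycle by (ii). It is $\eta_j$-transverse to $\omega(T_xS_{j-1})$ for $x\in\tau$, by (i), (b) and the continuity of $\omega$. By (c), these planes lie in one class $\alpha(\tau)$, and we put $g_\tau:=h_{\alpha(\tau)}(q_\tau)$. Then $G_{j-1}$ satisfies (i) and (iii), and (iii) gives $(\partial\otimes\partial)G_{j-1}=0$.

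It remains to check the support. Let $\rho$ be a $(j-2)$-simplex contained in $S_{j-1}$. By (c), all $\tau$ having $\rho$ as a face have the same class $\alpha$. So the coefficient of $\rho$ in $(\partial\otimes1)G_{j-1}$ is $h_\alpha(\sum_\tau[\tau:\rho]\,q_\tau)$, where $[\tau:\rho]$ is the incidence number. This is zero because $\partial^2=0$.

The sum $w$ of the absolute values of all integer coefficients of $G_0,\dots,G_n$ is bounded, since the number of simplices is bounded and only finitely many $h_\alpha$ are used.

\smallskip\noindent\emph{Step 3: a degree.}
Choose $T>n(1+\max_A|u|)$. Let $\Delta\subseteq\RR^n$ be the simplex with vertices $0,Te_1,\dots,Te_n$, and let $\Delta'$ be its facet opposite to $0$. For $J=\{a_1<\dots<a_i\}$, let $[J]$ be the oriented face $[0,Te_{a_1},\dots,Te_{a_i}]$. Then $\partial[J]=-[\partial J]$ modulo $\Delta'$. Replacing each $\sigma\otimes J$ by $\sigma\times[J]$, we regard $G_j$ as a cellular $n$-chain of $A\times\Delta$. By (iii), for suitable signs the chain $G:=G_n\pm G_{n-1}\pm\dots\pm G_0$ is a cycle modulo $A\times\Delta'$.

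For $t\in[0,1]$ put $\Phi_t(x,v):=tu(x)+v$. If $|c|<1$, then each $\Phi_t$ maps $A\times\Delta'$ into $\RR^n\setminus\{c\}$. Hence $\Phi_0$ and $\Phi_1$ send $G$ to the same element $d$ of $H_n(\RR^n,\RR^n\setminus\{c\})=\ZZ$. We choose $c$ as follows.
\begin{itemize}
\item It is so small that $u-c$ has at least $p$ zeros in $S_n$, and that $u-c$ satisfies \eqref{adapted} with $2\delta$ on $A$. This is possible by Remark (1), the compactness of $A$ and the fact that $\omega$ is a coframe.
\item It avoids the coordinate hyperplanes and the images under $\Phi_0$ and $\Phi_1$ of the $(n-1)$-skeleton of $A\times\Delta$. These sets have measure zero.
\end{itemize}
Then $d$ is the sum of the degrees over $c$ of the cells of $G$, counted with their coefficients.

For $\Phi_0$ only the cells of $G_0$ contribute, each with degree $0$ or $\pm1$. So $|d|\le w$. For $\Phi_1$, the contribution of $G_n$ is the number of zeros of $u-c$ in $A$, by Remark (1). So it is at least $p$.

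Consider a cell $\sigma\times[J]$ of $G_j$ with $j<n$. By (i), $\sigma$ lies in the interior $Y$, taken in $S_j$, of the set of all $x$ such that $J$ is $\eta$-transverse to $\omega(T_xS_j)$. On $Y$ the tuple $\omega_{J^c}$ is a coframe, and $(u-c)_{J^c}$ is $(2\delta/\eta)$-adapted to it, hence $\delta_j$-adapted. The systems $(Y,\omega_{J^c})$ form a definable family. By induction, $(u-c)_{J^c}$ has at most $N'$ zeros in $Y$, with $N'$ bounded. If $(x,v)$ is a point of the cell with $\Phi_1(x,v)=c$, then $x$ is one of these zeros, $v$ is determined by $x$, and $\Phi_1$ restricted to the cell is a local diffeomorphism at $(x,v)$. So the degree of the cell is at most $N'$ in absolute value. Altogether $p\le w+wN'$.
\end{proof}

\subsection*{Fiber cutting}
A system $(M,\omega)$ is \textbf{regular} if $M$ is a $C^2$-cell and $\omega$ is $C^1$ and of constant rank. By cell decomposition and induction on dimension, the members of a definable family of systems can be partitioned into boundedly many regular systems from another definable family. We can also arrange that a given linear projection has constant rank on $\ker\omega$ in each of them.

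\begin{lemma}\label{manifold}
If $\delta<1$, then a $\delta$-leaf $W$ of a regular system $(M,\omega)$ is a closed $C^1$-submanifold of $M$ with tangent spaces $\ker\omega$.
\end{lemma}

\begin{proof}
Let $W=u^{-1}(0)$ and $x\in W$, let $\rho$ be the rank of $\omega$, and put $k:=\dim M-\rho$. By Remark (1), some $\rho$ components of $u$ have independent differentials at $x$. Near $x$ their zero set $W'\supseteq W$ is a $k$-dimensional $C^1$-manifold with $T_xW'=\ker\omega_x$. Choose $k$ vector fields of class $C^1$ spanning $\ker\omega$ near $x$. Composing their flows and applying the result to $x$ gives an immersion of a neighbourhood of $0\in\RR^k$ into $M$ with image in $W$. This image is a neighbourhood of $x$ in $W'$, so $W=W'$ near $x$.
\end{proof}

\begin{prop}\label{components}
The members of a quasi-pfaffian collection have a bounded number of components.
\end{prop}

\begin{proof}
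Let $n\ge1$ and $\delta:=\frac1n\min_{d\le n}\delta_d$. It suffices to bound the number of components of the $\delta$-leaves $W=u^{-1}(0)$ of a definable family of systems $(M,\omega)$ of $n$ forms. We argue by induction on the largest dimension $d$ of the manifolds. We may assume that all systems are regular, of dimension $d$ and rank $\rho$.

Suppose $\rho=d$. At each point, choose a set $I$ of $d$ indices such that the corresponding minor of $\omega$ has largest absolute value. Then $|\omega(v)|\le n|\omega_I(v)|$ by Cramer's rule. After a further partition we may assume that $I$ is constant. So $u_I$ is $\delta_d$-adapted to the coframe $\omega_I$, and Theorem \ref{count} applies.

Suppose $\rho<d$. Identify each $M$ with $\RR^d$ by a definable family of $C^2$-diffeomorphisms. For $a\in\RR^d$ put $B_a:=\{x:\ x-a\perp\ker\omega_x\}$. The set $\{(x,a):x\in B_a\}$ has dimension $d+\rho<2d$, so $\dim B_a<d$ for some $a$. Each component of $W$ has a point at least Euclidean distance from $a$, and this point lies in $B_a$ by Lemma \ref{manifold}. So $W$ has at most as many components as $W\cap B_a$. Now apply the inductive hypothesis to cells partitioning those sets $B_a$ that have dimension less than $d$.
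\end{proof}

\subsection*{Limits}
The next three lemmas adapt the corresponding facts about $T^\infty$-limits in \cite{LiS}.

\begin{lemma}\label{operations}
Let $\F$ and $\F'$ be limit families.
\begin{enumerate}
\item The members of $\F$ have a bounded number of components.
\item The closure of $\F$, its images under coordinate projections and permutations, and the families of all $K\times K'$ and of all $K\cup K'$, with $K\in\F$ and $K'\in\F'$, are limit families.
\item For a definable family $\mathcal C$ of closed sets, $\{K\cap C:K\in\F,\ C\in\mathcal C\}$ is a limit family.
\end{enumerate}
\end{lemma}

\begin{proof}
A bound on the number of components survives projections, closures and Hausdorff limits, so (1) follows from Proposition \ref{components}. Part (2) follows from Remark (4).

For (3), let $\F$ come from $\LL$, and let $C_\epsilon$ be the open $\epsilon$-neighbourhood of $C$. The sets $L\cap\Pi^{-1}(C_\epsilon)$, for $L\in\LL$, $C\in\mathcal C$ and $\epsilon>0$, form a quasi-pfaffian collection. Let $K=\lim_k\cl\Pi(L_k)$. For each $\epsilon$, a subsequence of $\cl(\Pi(L_k)\cap C_\epsilon)$ converges to a set $K_\epsilon$ with $K\cap C\subseteq K_\epsilon\subseteq K\cap\cl(C_\epsilon)$. Hence $K_\epsilon\to K\cap C$ as $\epsilon\to0$.
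\end{proof}

\begin{lemma}\label{thin}
A Hausdorff limit of nowhere dense members of one limit family $\F$ is nowhere dense.
\end{lemma}

\begin{proof}
We use Vitushkin's counting argument \cite{YC}. By Lemma \ref{operations}, the sections of members of $\F$ by affine subspaces have a bounded number of components. Let $K\in\F$ be a nowhere dense subset of $\RR^m$, and let $0<t<1$. Choose a cubical grid of mesh $t$ with no vertex in $K$. In each closed cube meeting $K$, choose a face $F$ of least dimension meeting $K$. Then $\dim F\ge1$, and the relative interior of $F$ contains a component of the section of $K$ by the affine span of $F$.

Only $O(t^{1-m})$ such spans occur, and each face lies in at most $2^m$ cubes. So $K$ meets $O(t^{1-m})$ cubes, and its $t$-neighbourhood has volume $O(t)$, with constants depending only on $\F$. A limit of such sets therefore has measure zero.
\end{proof}

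\begin{lemma}\label{boundary}
The boundary of a limit $K\subseteq\RR^m$ is contained in a nowhere dense limit.
\end{lemma}

\begin{proof}
Let $K$ come from $\LL$. For $L\in\LL$, take a cover $M_1,\dots,M_N$ as in the definition, with $\delta=1/2$. The sets $L\cap\bigcup_iM_i^\epsilon$ are compact and increase to $L$. As $L$ and $\epsilon$ vary they form a quasi-pfaffian collection, by Remark (4). So we may assume that all members of $\LL$ are compact.

Take covers for this new collection, again with $\delta=1/2$. Refine them so that each $(M_i,\omega)$ is regular and $\Pi$ has constant rank $r_i$ on $\ker\omega$ in $M_i$. By Lemma \ref{manifold} and the rank theorem, $\Pi(L\cap M_i)$ is open if $r_i=m$ and has measure zero otherwise. Hence
$$\bd\Pi(L)\subseteq K_L:=\cl\Pi\Big(L\cap\bigcup_{r_i<m}M_i\Big)=\lim_{\epsilon\to0}\Pi\Big(L\cap\bigcup_{r_i<m}M_i^\epsilon\Big).$$
The sets under the limit sign are compact and nowhere dense. As $L$ and $\epsilon$ vary they lie in one limit family. By Lemma \ref{thin}, the sets $K_L$ are nowhere dense members of its closure.

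Write $K=\lim_k\Pi(L_k)$, and pass to a subsequence such that $K':=\lim_kK_{L_k}$ exists. By Lemma \ref{thin}, $K'$ is a nowhere dense limit. For large $k$, a given open ball centred on $\bd K$ meets both $\Pi(L_k)$ and its complement, so it meets $K_{L_k}$. Thus $\bd K\subseteq K'$.
\end{proof}

\section{O-minimality}\label{omin}

A \textbf{$Q$-set} is a set $\Pi(K\cap S)$, where $K$ is a limit and $S$ is definable.

\begin{lemma}\label{Qsets}
\begin{enumerate}
\item Limits, bounded definable sets and members of quasi-pfaffian collections are $Q$-sets.
\item The $Q$-sets are closed under finite unions, intersections and products, coordinate projections and permutations, and intersection with definable sets.
\item The closure of a $Q$-set is a limit, and a $Q$-set with empty interior is nowhere dense.
\end{enumerate}
\end{lemma}

\begin{proof}
A member $L$ of a quasi-pfaffian collection is a finite union of sets $\cl(L\cap M_i)\cap M_i$, and the rest of (1) is clear. Part (2) follows from Lemma \ref{operations}: for unions use an extra coordinate as in Remark (4), and for intersections cut the product with a diagonal.

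For (3), partition $S$ into cells $S_i$. Then $\Pi(K\cap S)$ is the increasing union of the sets $\Pi(K\cap\bigcup_iS_i^\epsilon)$, which lie in one limit family. Its closure is their Hausdorff limit, and Lemma \ref{thin} gives the last assertion.
\end{proof}

Put $I:=[-1,1]$. The only \textbf{decomposition} of $I^0$ has one cell. A decomposition of $I^{m+1}$ is obtained from one of $I^m$ by choosing continuous functions $-1=f_0<\dots<f_k=1$ on each cell; its cells are their graphs and the open bands between consecutive graphs. A \textbf{$Q$-decomposition} is one whose cells are $Q$-sets. A subset of $I^m$ is \textbf{constructible} if it is a boolean combination of limits.

Every cell of a $Q$-decomposition is constructible. Indeed, by induction this holds for its base $C$. In $C\times I$, a graph is the trace of its closure, and a band is the trace of its closure with two graphs removed.

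\begin{prop}\label{cells}
Any finitely many constructible subsets of $I^m$ are partitioned by a $Q$-decomposition of $I^m$. In particular, they are $Q$-sets.
\end{prop}

\begin{proof}
We follow \cite[Section 4]{Wil}. It suffices to treat limits. The case $m\le1$ follows from Lemma \ref{operations}(1). Assume the proposition for some $m\ge1$, and let $K_1,\dots,K_p\subseteq I^{m+1}$ be limits.

Call a constructible set $E\subseteq I^m$ \emph{good} if it carries continuous functions $-1=f_0<\dots<f_k=1$ whose graphs are $Q$-sets, such that each graph and each band is contained in or disjoint from each $K_a$. The bands are then $Q$-sets too, by Lemma \ref{Qsets}(2). By the inductive hypothesis, it is enough to cover $I^m$ by finitely many good sets.

By Lemma \ref{boundary}, there is a nowhere dense limit $B\subseteq I^{m+1}$ containing $I^m\times\{\pm1\}$ and every $\bd K_a$. Let $N$ bound the number of components of its fibers $B_x$. Let $H$ be the set of all $x$ such that $(x,0)$ lies in the closure of
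$$\{(x,y'-y):\ y,y'\in B_x,\ y<y'\}.$$
Then $H$ is a limit, and we claim that it is nowhere dense. Let $H_l$ be the $Q$-set of all $x$ such that $B_x$ has two distinct points at distance less than $1/l$. If $H$ contains an open ball $U$, then each $H_l$ is dense in $U$. By Lemma \ref{Qsets}(3), applied in smaller balls, the interior of $H_l$ is dense in $U$. By Baire's theorem $\bigcap_lH_l$ is not meagre. But for $x$ in this intersection $B_x$ is infinite, so it contains an interval. For each rational interval $J$, the set $\{x:J\subseteq B_x\}$ is closed and nowhere dense. This is a contradiction, and the claim follows.

Let $B_k$ be the $Q$-set of all $x$ such that $B_x$ has at least $k$ points. Then $\cl(B_{N+1})\subseteq H$, so the constructible sets
$$E_k:=\cl(B_k)\setminus(\cl(B_{k+1})\cup H),\qquad 2\le k\le N,$$
cover $I^m\setminus H$. Near a point outside $H$, the points of the fibers of $B$ are uniformly separated. As $B$ is compact, it follows that over $E_k$ the set $B$ consists of exactly $k$ graphs of continuous functions $f_0<\dots<f_{k-1}$. These graphs are $Q$-sets by Lemma \ref{Qsets}(2). The sets $\{x\in E_k:(x,f_i(x))\in K_a\}$ are $Q$-sets that are closed in $E_k$, so they are constructible.

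Take a $Q$-decomposition of $I^m$ partitioning all these sets, all $E_k$ and $H$. A cell contained in some $E_k$ is good, because the bands over it are connected and miss every $\bd K_a$.

A cell $C\subseteq H$ is not open. So a projection $\pi$ that omits one coordinate maps $C$ homeomorphically onto a subset of $I^{m-1}$. The set $(\pi\times\mathrm{id})(K_a\cap(C\times I))$ is a $Q$-set that is closed in $\pi(C)\times I$. Hence it is the trace on $\pi(C)\times I$ of its closure $K_a'$, which is a limit in $I^m$. Take a $Q$-decomposition of $I^m$ partitioning all $K_a'$. For each of its base cells $E\subseteq I^{m-1}$, the set $C\cap\pi^{-1}(E)$ is good, and these sets cover $C$.
\end{proof}

\begin{thm}\label{structure}
There is an o-minimal expansion $Q(\R)$ of $\R$ in which every $Q$-set is definable.
\end{thm}

\begin{proof}
Let $X=\Pi(K\cap S)\subseteq I^m$ be a $Q$-set. By Lemma \ref{operations}, linear images of limits are limits. So after rescaling the last coordinates we may assume $K\subseteq I^{m+r}$. Then $K\cap S$ is constructible. By Proposition \ref{cells}, $X$ is a union of cells of a $Q$-decomposition of $I^m$. Thus $I^m\setminus X$ is a $Q$-set and, if $m=1$, the set $X$ is a finite union of points and intervals.

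Let $\tau:\RR\to(-1,1)$ be a semialgebraic homeomorphism, acting coordinatewise on $\RR^m$. By the above and Lemma \ref{Qsets}, the sets $X$ for which $\tau(X)$ is a $Q$-set form an o-minimal structure. It contains all definable sets and all $Q$-sets.
\end{proof}

\section{Proof of Theorem A}\label{proofA}

From now on $\R$ is the o-minimal structure $\RR_{\mathcal G,\exp}$ of van den Dries and Speissegger \cite{DS}. It expands $\RR_{\an,\exp}$. If $q\ge1$ and a real power series is $q$-summable in the positive real direction, then $\R$ defines its sum on a small interval $(0,\epsilon)$. We put $\T:=Q(\R)$.

``Subanalytic'' means definable in $\RR_{\an}$. We restrict $\xi$ to a small cube, so that it is subanalytic. Compact arcs of trajectories are subanalytic, so we discard initial arcs of $\Gamma$ whenever convenient.

\subsection*{Planar systems}
The following proposition is where the leaves have to vary.

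\begin{prop}\label{planar}
Let $\Lambda=\diag(\lambda_1,\lambda_2)$ be a definable $C^1$-matrix on $(0,s_0)$, where $s_0<\infty$ and $\lambda_1\ge\lambda_2$. Let $G:(0,s_0)\times\RR^2\to\RR^2$ be a definable $C^1$-map with $\|\partial_wG\|\le\kappa$ for some constant $\kappa$. Then every bounded solution $H:(0,s_0)\to\RR^2$ of
$$w'=F(s,w):=\Lambda(s)w+G(s,w)$$
is definable in $\T$.
\end{prop}

\begin{proof}
Let $0<\delta<1$, and let $0<a<b<s_0$ satisfy $e^{\kappa(b-a)}-1\le\delta$. Suppose $B(t)$ is a continuous matrix with $\|B\|\le\kappa$, and let $\Phi(t,s)$ be the resolvent of $z'=(\Lambda+B)z$. For $s\in[a,b]$, the matrix $e^{-\int_s^t\lambda_1}\Phi(t,s)$ solves an equation with coefficient $\diag(0,\lambda_2-\lambda_1)+B$. The resolvent of the diagonal part has norm at most $1$ in forward time. So variation of constants and Gronwall's lemma give the first of the estimates
\begin{equation}\label{rows}
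\big|e^{-\int_s^b\lambda_1}(\Phi(b,s)z)_1-z_1\big|\le\delta|z|,\qquad
\big|e^{-\int_s^a\lambda_2}(\Phi(a,s)z)_2-z_2\big|\le\delta|z|.
\end{equation}
The second follows in the same way in backward time.

Put $M:=(a,b)\times\RR^2$ and $\omega:=dw-F\,ds$. For $(s,w)\in M$, let $\tilde H$ be the solution through $(s,w)$; it exists on all of $(0,s_0)$. Put
$$u(s,w):=\big(\tilde H_1(b)-H_1(b),\ \tilde H_2(a)-H_2(a)\big).$$
This map is $C^1$. We have $du_1=(\Phi(b,s)\omega)_1$ and $du_2=(\Phi(a,s)\omega)_2$, where $\Phi$ is the resolvent for $B=\partial_wG(t,\tilde H(t))$. By \eqref{rows}, $u$ is $\delta$-adapted to $\omega$. It is constant on paths tangent to $\ker\omega$.

The difference $z=\tilde H-H$ also solves an equation $z'=(\Lambda+B)z$ with $\|B\|\le\kappa$. If $u(s,w)=0$, then \eqref{rows} gives $|z(s)|\le\delta|z(s)|$, so $z=0$. Hence $M\cap\gr H$ is a $\delta$-leaf.

Each interval $(a,b)$ with $0<a<b<s_0$ is covered by subintervals that are short enough for the argument above, and their number is bounded in terms of $\delta$, $\kappa$ and $s_0$. So the graphs of the restrictions of $H$ to all such intervals form a quasi-pfaffian collection. The set $\cl(\gr H)$ is a Hausdorff limit of their closures, and $\gr H=\cl(\gr H)\cap((0,s_0)\times\RR^2)$.
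\end{proof}

\subsection*{Reduction to an elementary singularity}
Let $\Gamma$ be as in Theorem A, parametrized by a solution $\gamma$ of $\xi$; replace $\xi$ by $-\xi$ if necessary. The next lemma is a Rolle argument in the spirit of \cite{CMS1}.

\begin{lemma}\label{suban}
For every subanalytic $A\subseteq\RR^3$, the point $\gamma(t)$ eventually stays in $A$ or eventually stays outside $A$.
\end{lemma}

\begin{proof}
Subanalytic subsets of $\RR^2$ are semianalytic \cite[Theorem 6.1]{BM}. So the lemma holds for their preimages under coordinate projections. Take an analytic cell decomposition compatible with $A$ and the domain of $\xi$. Refine its base so that $\xi(z-g)$ has constant sign on each graph cell $z=g(x,y)$ that lies in this domain over an open base cell. Then $\gamma$ eventually stays in $D\times\RR$ for some base cell $D$.

If $D$ is not open, then some coordinate projection to $\RR^2$ is injective on $D\times\RR$, and we are done. Let $D$ be open, and let $g$ be as above. If the sign is nonzero, then $(z-g)\circ\gamma$ has a nonzero derivative of the same sign at all its zeros, so it has at most one zero. If the sign is zero, then $\xi$ is tangent to $\gr g$, and $(z-g)\circ\gamma$ vanishes identically or nowhere. So $\gamma$ eventually stays in one cell.
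\end{proof}

Suppose that $\gamma$ eventually stays in a subanalytic set of dimension less than $3$. Choose an analytic cell $M$ of least dimension with this property. If $\dim M=1$, then $\Gamma$ is subanalytic. If $\dim M=2$, identify $M$ with an open subset of $\RR^2$ by a coordinate projection. By Lemma \ref{suban} and minimality, we may shrink $M$ so that $\xi$ is tangent to $M$ and $\xi x\ne0$ on $M$. Then $\Gamma$ is, up to its endpoint, the graph of a solution $h$ of an analytic, subanalytic equation $y'=f(x,y)$ on an open interval $J$. The function $u=y-h(x)$ exhibits it as a $0$-leaf of $(M\cap(J\times\RR),\,dy-f\,dx)$. So $\Gamma$ is definable in $\T$.

We may therefore assume that $\gamma$ is \textbf{transcendental}, that is, it eventually avoids every subanalytic set of dimension less than $3$. By Lemma \ref{suban}, the germs $f\circ\gamma$ with $f$ subanalytic form a Hardy field. In particular they have limits in $[-\infty,\infty]$, and l'H\^opital's rule applies to them.

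Reduction of singularities along such trajectories goes back to Cano, Moussu and Rolin \cite{CMR}. We use the global theorem of Panazzolo \cite{Pan}. It provides a proper analytic map $\pi$ from a three-dimensional analytic manifold with corners onto a neighbourhood of $0$, which is a diffeomorphism over the complement of a closed subanalytic set of dimension less than $3$. Near each point, the lifted line field is spanned by an analytic vector field that either does not vanish or has non-nilpotent linear part.

Cover the preimage of a small closed cube by finitely many compact coordinate boxes. By Lemma \ref{suban}, the lift of $\gamma$ eventually stays in one of them, and its coordinates have limits. The lift is again transcendental and satisfies Lemma \ref{suban}, and it is interdefinable with $\Gamma$ over $\RR_{\an}$. Its limit point is singular, since otherwise the lift would lie in an analytic curve. So, after replacing $\xi$ and $\gamma$ by their lifts and reparametrizing, we assume that $\xi(0)=0$ and that $D\xi(0)$ is not nilpotent.

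The direction of $\gamma$ tends to a unit vector $e$. By l'H\^opital's rule, the direction of $\gamma'$ tends to $-e$. Since $\gamma'/|\gamma|\to D\xi(0)e$, we get $D\xi(0)e=\mu e$ with $\mu\le0$. There are three cases.

\subsection*{Case 1: $\mu<0$}
Then $\gamma$ tends to $0$ exponentially, so it lies in the stable manifold, which is analytic. By transcendence, all eigenvalues have negative real part. Hence the Poincar\'e--Dulac normalization converges \cite[Chapter I]{IY}.

If all eigenvalues are real, then the normal form is a triangular polynomial system in real analytic coordinates. The coordinates of $\gamma$ are then polynomials in $t$ and real exponentials $e^{\lambda t}$. So $\Gamma$ is definable in $\RR_{\an,\exp}$.

Suppose that the eigenvalues are $\mu,\lambda,\bar\lambda$ with $\lambda$ not real. Comparing imaginary and real parts shows that $\lambda=m_1\mu+m_2\lambda+m_3\bar\lambda$ has no solution in natural numbers with $m_1+m_2+m_3\ge2$. So one complex normalizing coordinate $\zeta$ satisfies $\xi\zeta=\lambda\zeta$, and $\zeta\circ\gamma=ce^{\lambda t}$. But $c\ne0$ contradicts non-oscillation, and $c=0$ contradicts transcendence.

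\subsection*{Case 2: $\mu=0$ is a double eigenvalue}
Let $\lambda_0\neq0$ be the remaining eigenvalue. Choose linear coordinates $(x,y,z)$ in which $e$ points along the positive $x$-axis, the generalized kernel of $D\xi(0)$ is $\{z=0\}$, and the $z$-axis is the $\lambda_0$-eigenspace.

We apply Takens' theorem \cite{Tak}; its non-resonance condition is automatic for a single hyperbolic eigenvalue. It gives $C^3$-coordinates $(\bar x,\bar y,\bar z)$, tangent to $(x,y,z)$ at $0$, in which $\xi$ reads
$$w'=\eta(w),\qquad \bar z'=\lambda(w)\bar z,\qquad\text{where }w=(\bar x,\bar y).$$
Here $\eta$ and $\lambda$ are at least $C^1$, the matrix $D\eta(0)$ is nilpotent, and $\lambda(0)=\lambda_0$. Write $\gamma(t)=(w(t),\bar z(t))$. Since the direction of $\gamma'$ tends to $-e$, the curve $w(t)$ is eventually the graph $\bar y=g(\bar x)$ of a $C^1$-function on an interval $(0,x_0)$, and $g'(\bar x)\to0$ as $\bar x\to0$.

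\begin{lemma}\label{centre}
There is a $C^1$-function $h$ near $0\in\RR^2$ such that $Dh(0)=0$, $\eta h=\lambda h$, and $\bar z(t)=h(w(t))$ for large $t$.
\end{lemma}

\begin{proof}
If $\lambda_0>0$, then $\bar z(t)\to0$ forces $\bar z(t)=0$, and we take $h=0$. Let $\lambda_0<0$. Choose a Euclidean norm on $\RR^2$ for which $\|D\eta(0)\|<|\lambda_0|/8$. Using a cut-off, modify $\eta$ and $\lambda$ outside a small neighbourhood of $0$ so that they are $C^1$ on $\RR^2$, with $\|D\eta\|\le|\lambda_0|/4$, $\lambda\le\lambda_0/2$ and $D\lambda$ bounded. Let $\psi_s$ be the flow of $\eta$.

Choose $t_0$ such that $w(t)$ stays in the unmodified region for $t\ge t_0$. Let $\phi\ge0$ be a compactly supported $C^1$-function that vanishes near $0$ and is positive at $w(t_0)$. Put
$$h_0(w):=\int_{-\infty}^0\phi(\psi_sw)\exp\Big(\int_s^0\lambda(\psi_rw)\,dr\Big)\,ds.$$
Since $\|D\psi_s\|\le e^{|\lambda_0s|/4}$, the integrand and its $w$-derivative are $O(e^{-|\lambda_0s|/4})$. So $h_0$ is $C^1$. The formula gives $Dh_0(0)=0$, $\eta h_0=\lambda h_0+\phi$, and $h_0(w(t))>0$ for $t\ge t_0$. For large $t$, the functions $h_0(w(t))$ and $\bar z(t)$ solve the same scalar linear equation. So a constant multiple of $h_0$ has the required properties.
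\end{proof}

For small $r>0$, consider the open subanalytic set
$$M_r:=\{0<x<r,\ |y|<x,\ |z|<x,\ \xi x\ne0\}.$$
The curve $\gamma$ eventually stays in $M_r$, and $0<\bar x<x_0$ on $M_r$. On $M_r$ put
$$\omega:=\Big(dy-\frac{\xi y}{\xi x}\,dx,\ dz-\frac{\xi z}{\xi x}\,dx\Big),\qquad u:=\big(\bar y-g(\bar x),\ \bar z-h(\bar x,\bar y)\big).$$
Then $u^{-1}(0)=\Gamma\cap M_r$. This set contains every path in $M_r$ that meets it and is tangent to $\ker\omega=\RR\xi$.

Each surface $\{u_i=0\}$ is invariant under $\xi$. So at its points $du_i(\xi)=0$, which means that
$$du_i=(\partial_yu_i)\,\omega_1+(\partial_zu_i)\,\omega_2.$$
The matrix $\partial u/\partial(y,z)$ tends to the identity uniformly on $M_r$ as $r\to0$. Hence, for every $\delta>0$, there is an $r$ such that $\Gamma\cap M_r$ is a $\delta$-leaf of $(M_r,\omega)$. The remainder $\Gamma\setminus M_r$ is subanalytic, and each of its cells is a leaf of the zero system on that cell. So $\{\Gamma\}$ is quasi-pfaffian, and $\Gamma$ is definable in $\T$.

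\subsection*{Case 3: $\mu=0$ is a simple eigenvalue}
Choose linear coordinates $(x,y)\in\RR\times\RR^2$ in which $e$ points along the positive $x$-axis and $\xi$ reads $x'=\alpha(x,y)$, $y'=\beta(x,y)$. Here $\alpha$ and $\beta-By$ have order at least $2$, and $B$ is invertible. Then $\Gamma$ is the graph of a function $h(x)=o(x)$ with $h'\to0$ and $\alpha(x,h)h'=\beta(x,h)$. As $B$ is invertible, this equation has a unique formal solution $\hat y\in x^2\RR[[x]]^2$. Let $\hat y_K$ be its $K$-jet.

First, \emph{$h$ is asymptotic to $\hat y$}. Indeed, $z:=h-\hat y_K$ satisfies
$$\alpha(x,h)z'=(B+o(1))z+O(x^{K+1}),\qquad \alpha(x,h)=O(x^2).$$
If $z$ is not $O(x^{K+1})$, then $|z|/x^{K+1}$ increases to $\infty$ as $x$ decreases to $0$. Hence $0\le|z|'\le(K+1)|z|/x$, and l'H\^opital's rule gives $z'=O(|z|/x)$. But then $Bz=o(|z|)$, which is impossible.

Second, \emph{$\alpha(x,\hat y)\ne0$}. Otherwise $\beta(x,\hat y)=0$, so $\hat y$ converges by the implicit function theorem. Then $z:=h-\hat y$ is nonzero by transcendence. We have $\alpha(x,h)=O(|z|)$ and $\beta(x,h)=(B+o(1))z$, which contradicts $h'\to0$.

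So $\alpha(x,\hat y)$ has finite order $p+1\ge2$. Put $F:=\beta/\alpha$. Then $x^{p+1}F(x,\hat y_{p+2}+x^{p+2}v)$ is analytic in $(x,v)$ near $0$. The matrix $\hat A:=\partial_yF(x,\hat y)$ has a pole of order $p+1$, and its leading coefficient is a nonzero multiple of $B$.

We apply the real version of Turrittin's theorem \cite{BCS} (see also \cite[Section 2.1]{LS}) to $y'=\hat Ay$. In dimension two it says the following. There are integers $r\ge1$ and $q$, a real polynomial matrix $D(s)$ of degree less than $q$ and a real matrix $C$ such that, for every $N$, a substitution $x=s^r$, $y=T(s)w$, with $T$ a real polynomial matrix and $\det T\not\equiv0$, yields
$$s^{q+1}w'=\big(D(s)+s^qC+O(s^{q+1+N})\big)w.$$
Moreover, we may assume that one of the following holds:
\begin{enumerate}
\item[(R)] $D$ is diagonal, and $C$ commutes with $D$ and has real eigenvalues;
\item[(C)] identifying $\RR^2$ with $\CC$, the matrix $D+s^qC$ is multiplication by a complex polynomial that is not real.
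\end{enumerate}
Since the exponential parts of a linear system are invariants and $B$ is invertible, we have $q=rp\ge1$, and $D(0)$ is invertible.

Fix $N\ge2\|C\|$ and a corresponding $T$. In the equation $y'=F(x,y)$, substitute $x=s^r$ and $y=\hat y_K(s^r)+s^\nu T(s)w$. By Taylor's formula, if $\nu$ is large and $K$ is large compared with $\nu$, we obtain
\begin{equation}\label{final}
s^{q+1}w'=\big(D(s)+s^q(C-\nu)\big)w+s^{q+1+N}V(s,w),
\end{equation}
with $V$ analytic near $0$. The trajectory $\Gamma$ becomes the graph of a solution $H(s)=O(s^N)$ of \eqref{final} that is asymptotic to a formal solution $\hat H$. This graph is transcendental, satisfies Lemma \ref{suban}, and is interdefinable with $\Gamma$ over $\RR_{\an}$.

\smallskip\noindent\emph{Subcase \textup{(R)}.}
Multiply $V$ by a semialgebraic $C^1$-function of $w$ that has small support and equals $1$ near $0$. Substitute $w=s^Cv$; the matrix $s^C$ is definable because $C$ has real eigenvalues. We get
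$$v'=\big(s^{-q-1}D(s)-\nu/s\big)v+s^Ns^{-C}V(s,s^Cv).$$
Since $\|s^{\pm C}\|\le s^{-\|C\|}$ for $s<1$, the last term has bounded $v$-derivative, and $s^{-C}H$ is bounded. For small $s$, the two diagonal entries of the first matrix are in a fixed order. So $\Gamma$ is definable in $\T$ by Proposition \ref{planar}.

\smallskip\noindent\emph{Subcase \textup{(C)}.}
Write $D+s^q(C-\nu)=a(s)+ib(s)$, with real polynomials $a$ and $b\ne0$ of degree at most $q$. Let $\Theta$ be a primitive of $s^{-q-1}(a+ib)$. Then $\im\Theta\to\pm\infty$ as $s\to0$. If $\tilde H\ne H$ is another solution of \eqref{final} that stays near $0$, then $Z:=\tilde H-H$ satisfies $Z'/Z=\Theta'+O(1)$. So
\begin{equation}\label{spiral}
Z=\exp(\Theta+O(1)).
\end{equation}
If $\hat H$ converged, we could take its sum for $\tilde H$, by transcendence, and \eqref{spiral} would contradict non-oscillation. So $\hat H$ diverges. Call a function \emph{flat} if it is $O(s^k)$ for every $k$.

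Suppose that $e^{\re\Theta}$ is not flat. By \eqref{spiral}, $H$ is the only solution asymptotic to $\hat H$. Moreover $a(0)\le0$, so the invertible matrix $D(0)$ has no positive real eigenvalue. Under this condition $\hat H$ is $q$-summable in the positive real direction, and its sum is a real solution \cite{Br}. This sum must be $H$, so $\Gamma$ is definable in $\R$.

Suppose finally that $e^{\re\Theta}$ is flat. Then the lowest term of $a$ has degree less than $q$ and a positive coefficient. So \eqref{final} is in the \emph{interlaced final form} of \cite[Section 2]{LSS2}. For such a system with divergent formal solution, the main theorem of \cite{LSS2} states that every solution asymptotic to $\hat H$ generates an o-minimal, polynomially bounded expansion of $\RR_{\an}$. In particular, $\RR_{\an,\Gamma}=\RR_{\an,H}$ is o-minimal.

\begin{proof}[End of the proof of Theorem A]
In every case but the last, $\Gamma$ is definable in $\T$. This proves part (1). For part (2), it remains to show that in the last case the original trajectory $\Gamma$ is interlaced with a non-oscillating trajectory of its pencil.

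Since $\re\Theta'\to+\infty$, the difference of two nearby solutions of \eqref{final} shrinks as $s$ decreases. So there is a solution $\tilde H\ne H$ that stays near $0$. By \eqref{spiral}, $Z=\tilde H-H$ is flat and $\arg Z\to\pm\infty$.

Let $\Psi(s,w)$ be the composite of all the substitutions made above. It is a subanalytic, analytic diffeomorphism on a neighbourhood of $\gr H$, and it maps $\gr H$ onto the original $\Gamma$. A subanalytic set containing the germ of $\gr H$ contains it in its interior, by transcendence. As $\RR_{\an,H}$ is polynomially bounded, it contains the germ of a horn $\{|w-H(s)|<s^k\}$, and hence the germ of $\gr\tilde H$. So $\tilde\Gamma:=\Psi(\gr\tilde H)$ is a trajectory that eventually lies in the same subanalytic sets as $\Gamma$. In particular, it is non-oscillating and has the same iterated tangents.

Choose linear coordinates $(x,y)\in\RR\times\RR^2$ in the original space in which $\Gamma$ and $\tilde\Gamma$ are the graphs of functions $f$ and $\tilde f$ of $x>0$. The map $\Xi:=\Psi_y-f\circ\Psi_x$ is definable in $\RR_{\an,H}$ and analytic near $\gr H$. It vanishes on $\gr H$, and $L(s):=\partial_w\Xi(s,H(s))$ is invertible. By polynomial boundedness, $L^{-1}$ is $O(s^{-k})$ for some $k$, and so are the second derivatives of $\Xi$ on a suitable horn. Since $Z$ is flat,
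$$(\tilde f-f)\big(\Psi_x(s,\tilde H(s))\big)=\Xi(s,\tilde H(s))=L(s)\big(Z(s)+o(|Z(s)|)\big).$$
Write $L(s)$ as the product of an orthogonal matrix and an upper triangular matrix with positive diagonal. The first factor is definable, so it has a limit as $s\to0$. The second preserves the horizontal half-axes and the upper half-plane, so it changes arguments by less than $\pi$. Therefore $\arg(\tilde f-f)\to\pm\infty$, as required.
\end{proof}

\section{Proof of Theorem B}\label{proofB}

We first find a curve that spirals around an analytic curve lying on no algebraic surface. We then hide the latter in an exceptional divisor, as in Osgood's example of a subanalytic set that is not semianalytic.

Put $\lambda:=1+i$, and consider the Laurent expansion
$$h(t):=\exp(t-\lambda/t)=\sum_{k\in\ZZ}a_kt^k,\qquad f(t):=\sum_{k\ge0}a_kt^k.$$
The function $f$ is entire. It is not a polynomial, since $k!\,a_k\to1$ as $k\to+\infty$, so it is transcendental over $\CC(t)$. The operator $t^2\frac d{dt}-\lambda-t^2$ annihilates $h$. It sends $f$ to a power series and $h-f$ to a series in the powers $t^k$ with $k\le1$. Hence $f$ and $w:=f+h$ both solve
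\begin{equation}\label{euler}
t^2w'=(\lambda+t^2)w+\ell_0+\ell_1t
\end{equation}
for suitable constants $\ell_0,\ell_1\in\CC$.

\begin{lemma}\label{indep}
The functions $t$, $\re f(t)$ and $\im f(t)$ of the real variable $t$ are algebraically independent over $\RR$.
\end{lemma}

\begin{proof}
Their transcendence degree is at least $2$. If it equals $2$, then the ideal of their relations is generated by an irreducible polynomial $P(t,w_1,w_2)$. Let $\theta$ be the real polynomial vector field given by \eqref{euler}, with $\theta t=t^2$ and $w=w_1+iw_2$. It preserves this ideal, so $\theta P=cP$ for a real polynomial $c$.

Let $n(t)$ be the value of $\partial_{w_1}P+i\,\partial_{w_2}P$ at $(t,f(t))$. This analytic function is not identically zero, because $P$ involves $w_1$ or $w_2$ and divides none of its nonzero partial derivatives. Differentiating $\theta P=cP$ with respect to $w_1$ and $w_2$ and restricting to the curve gives
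$$t^2n'=\big(c(t,f(t))-\bar\lambda-t^2\big)\,n.$$
As $t^2n'/n\to0$ for $t\to0$, we get $c(0,f(0))=\bar\lambda$. This is impossible, since $c$ is real.
\end{proof}

For $0<t\le1$ put
$$x:=e^{-1/t},\qquad y:=xt,\qquad z:=x\,w(t)\in\CC=\RR^2,$$
and let $\Gamma\subseteq\RR^4$ be the resulting curve. Since $x\,dt/dx=t^2$, it is the graph of a solution of the polynomial system
$$x^3\frac{dy}{dx}=x^2y+xy^2,\qquad x^3\frac{dz}{dx}=\big((1+\lambda)x^2+y^2\big)z+\ell_0x^3+\ell_1x^2y,$$
and it tends to $0$ as $t\to0$.

Let $F$ be a nonzero real analytic germ at $0\in\RR^4$, with lowest homogeneous part $F_d$. Both $x$ and $h$ are flat as $t\to0^+$. So along $\Gamma$ we have, for every $k$,
$$F=x^d\big(F_d(1,t,\re f(t),\im f(t))+O(t^k)\big).$$
By Lemma \ref{indep}, the first term in the parentheses is a nonzero analytic function of $t$. Hence $F$ eventually has a constant nonzero sign on $\Gamma$, and $\Gamma$ is non-oscillating.

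On the other hand, $\RR_{\an,\Gamma}$ defines the function $w$ on $(0,1]$, via $t=y/x$ and $w=z/x$, and it defines the restriction of $f$ to $[0,1]$. So it defines
$$\re(w-f)=e^{t-1/t}\cos(1/t)$$
on $(0,1]$, a function with infinitely many isolated zeros. Thus $\RR_{\an,\Gamma}$ is not o-minimal. \qed

\end{document}
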